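# Logarithmic corrections in the Heisenberg chain and the four-state Potts model from local height probabilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground-state spin correlation of the spin-1/2 Heisenberg antiferromagnetic chain is of order $(-1)^r(\log r)^{1/2}/r$, and that the two-point function of the critical planar four-state Potts model is of order $r^{-1/4}(\log r)^{-1/8}$. Both estimates hold up to multiplicative constants. They follow from a finite-size determinant representation for the Fourier transform of a local height probability in the underlying loop model.

## 1 Introduction

The spin-1/2 Heisenberg antiferromagnetic chain is the model for which the Bethe Ansatz was invented [1]. On a ring of even length $L$, its Hamiltonian is $\sum_j\vec\sigma_j\cdot\vec\sigma_{j+1}$. Its ground state can be described by a gas of non-crossing loops of weight 2 [2]. The same loops are the cluster boundaries of the critical random-cluster model with $q=4$, which represents the four-state Potts model [3].

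Both systems have a marginally irrelevant operator, so their correlations are not expected to be pure powers. Renormalization group arguments predict

$$\langle\sigma^z_1\sigma^z_{1+r}\rangle\asymp(-1)^r\,\frac{(\log r)^{1/2}}{r}\tag{1.1}$$

for the chain [4, 5], and

$$\mathrm{Prob}(\sigma_0=\sigma_x)-\tfrac14\asymp|x|^{-1/4}(\log|x|)^{-1/8}\tag{1.2}$$

for the Potts model [6]. Here $\asymp$ means that the ratio of the two sides stays between two positive constants.

The correlations of the chain have multiple integral representations [7, 8], but the number of integrals grows with the distance. On the probabilistic side, polynomial bounds follow from the crossing estimates of [9]. Recently the six-vertex height function was shown to converge to the Gaussian free field [10], critical exponents at $q=4$ were determined [11], and the loops were shown to have a conformally invariant limit [12]. An exponent, however, fixes a correlation only up to a factor $r^{o(1)}$, and the logarithms are invisible in the scaling limit. To our knowledge, neither (1.1) nor (1.2) has been proved.

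We prove both here. The main idea comes from the work of Levy-Bencheton and Terras on the cyclic solid-on-solid model [13]. There, a local height probability is a Fourier sum over a variable conjugate to the height. Each mode is a single determinant, namely the Gaudin determinant with the two halves of its kernel twisted by opposite phases. For large systems it becomes the Fredholm determinant of a convolution operator.

We establish a formula of this type for the height defined by the loops surrounding a point of a cylinder. (For loop weight 1, this observable was studied conjecturally by Mitra and Nienhuis [14].) In [13] the model is massive and the convolution acts on a circle. In our case it acts on an interval of length about $\frac2\pi\log L$, and the twist gives its symbol a jump or a zero. This Fisher–Hartwig singularity contributes a power of the length of the interval, that is, a power of $\log L$.

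Section 2 describes the ground state and its Bethe roots. Section 3 writes the local height probabilities as matrix elements of a twisted chain. Section 4 reduces these to determinants, whose asymptotics are found in Section 5. Section 6 deduces (1.1) and (1.2). Three appendices contain the remaining proofs.

## 2 The Heisenberg chain in the Bethe Ansatz framework

### 2.1 Twisted transfer matrices

Let $L=2n$, and let $P_{jk}$ exchange two copies of $\mathbb C^2$. For $g\in SL_2(\mathbb C)$ and inhomogeneities $\xi_1,\dots,\xi_L$, set

$$t_g(x)=\mathrm{tr}_a\big[g_a\,\mathcal L_{aL}(x)\cdots\mathcal L_{a1}(x)\big],\qquad\mathcal L_{aj}(x)=x-\xi_j-\tfrac i2+iP_{aj}.$$

For fixed $g$ these operators commute, by the Yang–Baxter equation. We take $\xi_j=0$, except in the proof of Proposition 4.1. They then also commute with

$$H_g=\sum_{j<L}(1-P_{j,j+1})+g_1(1-P_{L1})g_1^{-1}.$$

The Heisenberg Hamiltonian is $L-2H_{\rm id}$. The largest eigenvalue $E$ of $H_{\rm id}$ is simple, and its eigenvector has $n$ down spins and obeys Marshall's sign rule [15]. We write $\langle\cdot\rangle_L$ for expectation in this ground state, and $\tau(x)$ for the eigenvalue of $t_{\rm id}(x)$ on it.

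From now on,

$$g=\begin{pmatrix}0&-1\\1&2\end{pmatrix}.$$

This matrix is unipotent, so it has conjugates arbitrarily close to the identity. By continuity, $E$ is also a simple eigenvalue of $H_g$, and $t_g(x)$ acts by $\tau(x)$ on the corresponding right and left eigenvectors $|\Psi\rangle$ and $\langle\Psi'|$.

### 2.2 The ground state for large size

Let $p_a(\lambda)=a/\pi(a^2+\lambda^2)$ be the Cauchy density. The counting function and the Bethe equations are

$$Z(\lambda)=L\int_0^\lambda p_{1/2}-\sum_{k=1}^n\int_0^{\lambda-\lambda_k}p_1,\qquad Z(\lambda_j)=j-\frac{n+1}2.\tag{2.1}$$

For the XXZ chain with anisotropy $\cos\gamma$, $0<\gamma\le\pi/2$, one replaces $p_a$ by

$$p^\gamma_a(\lambda)=\frac\gamma\pi\,\frac{\sin2a\gamma}{\cosh2\gamma\lambda-\cos2a\gamma},\qquad\widehat{p^\gamma_a}(k)=\frac{\sinh\big((\frac\pi{2\gamma}-a)k\big)}{\sinh\frac{\pi k}{2\gamma}}.$$

We set $p_a^0=p_a$. A solution with distinct real roots defines a Bethe eigenvector, whose squared norm is a non-zero multiple of the Jacobian determinant of (2.1) [16]. For $\gamma=0$ and $Q(x)=\prod_j(x-\lambda_j)$, its transfer matrix eigenvalue is

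$$\frac{(x+\frac i2)^LQ(x-i)+(x-\frac i2)^LQ(x+i)}{Q(x)}.\tag{2.2}$$

Define

$$\rho(\lambda)=\frac1{2\cosh\pi\lambda},\qquad Z_\infty(\lambda)=L\int_0^\lambda\rho,\qquad y(\lambda)=\frac n2-|Z_\infty(\lambda)|.$$

Then

$$Z_\infty'=\frac n{\cosh\pi\lambda}=n\sin\frac{\pi y}n\ge2y.\tag{2.3}$$

We need estimates that hold up to the extreme roots. The next proof uses the continuity method of Yang and Yang [17]; see [18] for related bounds.

**Proposition 2.1.** *The ground state is given by a solution $\lambda_1<\dots<\lambda_n$ of (2.1), symmetric about $0$. In particular $\tau(x)$ equals (2.2). Moreover,*

$$Z=Z_\infty-G*s,\qquad G=\rho*p_{1/2},\qquad\|s\|_\infty\le\tfrac12,\tag{2.4}$$

*and $\frac14\le y(\lambda_n)\le\frac34$.*

*Proof —* Let $\gamma\in[0,\pi/2]$. Call a solution regular if it is increasing and symmetric, and $Z'>0$ on $J=[\lambda_1,\lambda_n]$. For such a solution put

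$$s(\lambda)=\tfrac12\sum_k\mathrm{sgn}(\lambda-\lambda_k)-Z(\lambda).$$

Then $Z+p_1^\gamma*Z=L\int_0^\lambda p^\gamma_{1/2}-p^\gamma_1*s$. Inverting the convolution gives $Z=Z_\infty-G*s$, with $G=\rho*p_{1/2}^{\gamma'}$ and $\gamma'=\pi\gamma/(\pi-\gamma)$. The function $p^{\gamma'}_{1/2}$ is non-negative and unimodal, with mass at most $1$ and maximum at most $2/\pi$. Hence $\|G\|_1\le\frac12$ and $\|G'\|_1\le\frac2\pi$.

Let $M=\|s\|_\infty$. We have $|s|\le\frac12$ on $J$, and the one-sided limits of $s$ at the roots are $\pm\frac12$. Also $s(\pm\infty)=0$, since $Z(\pm\infty)=\pm n/2$. If $M>\frac12$, the supremum is therefore attained at a point outside $J$ where $Z'=0$. There (2.3) gives $2y\le2M/\pi$, so $|s|\le y+M/2<M$, a contradiction.

Thus $M=\frac12$. It follows that $y(\lambda_n)=\frac12-G*s(\lambda_n)\in[\frac14,\frac34]$, and that $Z'\ge\frac12-\frac1\pi$ on $J$. The set of pairs formed by $\gamma$ and a regular solution is therefore compact.

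The Jacobian matrix $\delta_{jk}Z'(\lambda_j)+p^\gamma_1(\lambda_j-\lambda_k)$ is positive definite, because $\widehat{p_1^\gamma}\ge0$. At $\gamma=\pi/2$ we have $Z=Z_\infty$, and the regular solution is the filled Fermi sea of the XX chain. By the implicit function theorem and compactness, it continues to a regular solution for every $\gamma\in[0,\pi/2]$. Its Bethe vector never vanishes. The lowest energy with $n$ down spins is simple for every $\gamma$, by the Perron–Frobenius theorem, so this vector remains the ground state. ∎

From now on $\gamma=0$. For $x\in J$ let $d(x)=1+\mathrm{dist}(x,\partial J)$, and introduce the measure

$$\nu=\sum_{j=1}^n\frac{\delta_{\lambda_j}}{Z'(\lambda_j)}.$$

**Proposition 2.2.** *The interval $J$ has length $\ell=\frac2\pi\log L+O(1)$. For $F\in C^1(J)$,*

$$\Big|\int F\,d\nu-\int_JF\,dx\Big|\le C\sup_J\,(|F|+|F'|)\,e^{-d}.\tag{2.5}$$

*For $L$ large enough and $x\in J$,*

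$$p_1*\nu(x)\le1-c/d(x).\tag{2.6}$$

*The constants $c,C>0$ do not depend on $L$.*

*Proof —* By (2.3), $Z'_\infty(\lambda_n)\in[\frac12,\frac{3\pi}4]$. This gives the length of $J$, and $Z_\infty'\asymp e^{\pi d}$ on $J$. By (2.4), $|Z'-Z'_\infty|\le1/\pi$ and $Z''-Z''_\infty$ is bounded. So $Z'\asymp e^{\pi d}$ and $|Z''|\le CZ'$ on $J$.

Between two consecutive roots, $dZ$ is a probability measure and $\int F\,dx=\int(F/Z')\,dZ$. The left side of (2.5) is thus at most

$$|F/Z'|(\lambda_n)+\int_J|(F/Z')'|\,dx,$$

and (2.5) follows.

For (2.6) we need two more precise bounds. First, (2.3) and $y(\lambda_n)=\frac12-G*s(\lambda_n)$ give

$$Z'(\lambda_n)=\frac\pi2-(\pi G+G')*s(\lambda_n)+O(L^{-2}).$$

Since $|\rho'|\le\pi\rho$, the function $\pi G+G'$ is non-negative, with mass $\pi/2$. Hence $Z'(\lambda_n)\ge\frac\pi4-O(L^{-2})$, and $1/Z'(\lambda_n)\le1.28$ for large $L$.

Second, on $[1,\lambda_n]$ we have

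$$Z_\infty''+Z_\infty'=(1-\pi\tanh\pi\lambda)Z'_\infty\le-2Z_\infty'\le-1,$$

whereas $|(G''+G')*s|\le\frac12\|p'_{1/2}\|_1(\|\rho'\|_1+\|\rho\|_1)=3/\pi$. So $Z''\le-Z'$ on this interval.

Now take $F=p_1(x-\cdot)$, which satisfies $|F'|\le F$. Then $F/Z'$ increases on $[1,\lambda_n]$ and, likewise, decreases on $[\lambda_1,-1]$. Its total variation on $[-1,1]$ is $O(1/L)$. Compare its value at each non-extreme root with its $dZ$-average over the adjacent gap lying away from the origin. With $u_1=x-\lambda_1$ and $u_2=\lambda_n-x$, this gives

$$p_1*\nu(x)\le1-\frac1\pi\sum_{k=1,2}\Big(\operatorname{arccot}u_k-\frac{1.28}{1+u_k^2}\Big)+O(1/L).$$

The elementary inequality $\sin^2\phi\le\frac34\phi$ on $[0,\frac\pi2]$ shows that each bracket is at least $0.04\operatorname{arccot}u_k$. Since $d\le C\log L$, the error term is negligible and (2.6) follows. ∎

## 3 Local height probabilities in the Bethe Ansatz framework

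Colour the vertices of $\mathbb Z^2$ black and white alternately, with $o=(0,0)$ black and $o^*=(1,0)$ white. A configuration selects one diagonal, black or white, in each unit square (tile). In each tile, draw the two arcs that join midpoints of adjacent sides and avoid the diagonal. These arcs form loops, which separate black clusters from white clusters. Let $b_j=(j-\frac12,0)$.

On the cylinder $(\mathbb Z/L\mathbb Z)\times[-M,M]$, close the arcs around the black boundary vertices and give each loop weight 2. By Euler's formula, this is the random-cluster measure with $q=4$ and $p=2/3$ on the planar graph of black vertices [3]. We write $\mathbf P_L$ and $\mathbf E_L$ for its limit as $M\to\infty$ through even values. The corresponding measure on the plane is unique [9], and we denote it by $\mathbf P$.

Let $N$ be the number of contractible loops surrounding $o$. Give each of them an independent uniform sign, and let the height $h$ be the sum of these signs. The local height probabilities $\mathbf P_L(h=k)$ have Fourier transform

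$$\chi_L(\theta)=\mathbf E_L[e^{i\theta h}]=\mathbf E_L[(\cos\theta)^N].$$

Two of its values have a geometric meaning:

$$\chi_L(\tfrac\pi2)=\mathbf P_L(N=0),\qquad\chi_L(\pi)=\mathbf P_L(\text{the loop through }b_1\text{ is non-contractible}).\tag{3.1}$$

The second identity follows from an argument of [14]. Let $N^*$ count the contractible loops surrounding $o^*$. If the loop through $b_1$ is non-contractible, then $N=N^*=0$. Otherwise $|N-N^*|=1$. So $\frac12[(-1)^N+(-1)^{N^*}]$ is the indicator of the event. Finally, $N$ and $N^*$ have the same law, by the rotation invariance shown in the next proof.

Let $\mathsf m$ be the operator counting down spins.

**Proposition 3.1.** *We have*

$$\chi_L(\theta)=\frac{\langle\Psi'|e^{i\theta(\mathsf m-n)}|\Psi\rangle}{\langle\Psi'|\Psi\rangle},\tag{3.2}$$

$$\langle\sigma_j^z\sigma_k^z\rangle_L=(-1)^{j-k}\,\mathbf P_L(b_j\text{ and }b_k\text{ lie on the same loop}).\tag{3.3}$$

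Formula (3.3) is the usual loop representation [2]. For (3.2) we weight loops by the holonomy of a flat $SL_2$ connection, as in [19].

*Proof —* View the upper half-cylinder as a punctured disc. Its arcs pair $b_1,\dots,b_L$ without crossings. We call such a pairing, up to isotopy in the punctured disc, a link pattern. The Temperley–Lieb generators $e_1,\dots,e_L$ act on the span of the link patterns, with a factor 2 for each closed loop. So does the operator $T$ that adds a row of tiles. By the Yang–Baxter equation, $T$ commutes with $\sum_je_j$ [20]. It also commutes with rotations.

The expansion of $T^2$ contains the identity and every $e_j$, and any pattern can be reached from any other by a product of the $e_j$. So $T^2$ is primitive. Its Perron–Frobenius vector $\psi>0$ is rotation invariant and is an eigenvector of $\sum_je_j$. Under $\mathbf P_L$, the upper and lower patterns $(\alpha,\alpha')$ have probability proportional to

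$$\psi_\alpha\psi_{\alpha'}\,2^{\#\text{loops of }\alpha\cup\alpha'}.$$

Cut the disc from $o$ to the puncture. For $u\in SL_2(\mathbb C)$ of trace 2, define $|\alpha\rangle_u$ as a tensor product over the arcs of $\alpha$. Each arc carries the singlet $|{\uparrow\downarrow}\rangle-|{\downarrow\uparrow}\rangle$, with its odd end written first. If the arc crosses the cut, apply $u$ at its end with the smaller label. Define the covector ${}_u\langle\alpha|$ in the same way, with $u^{-1}$ in place of $u$.

Use the singlet to identify the even spin spaces with the dual of $\mathbb C^2$. Each arc then carries the parallel transport of a flat connection that jumps by $u$ across the cut. The $j$-th term of $H_u$ contracts two neighbouring sites and inserts a new arc. Any closed loop produced contributes $\mathrm{tr}\,1=\mathrm{tr}\,u^{\pm1}=2$. So this term acts as $e_j$, and $\sum_\alpha\psi_\alpha|\alpha\rangle_u$ satisfies the eigenvalue equation for $H_u$, with an eigenvalue independent of $u$. The same holds for the covectors.

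For $u={\rm id}$ this vector is non-zero and obeys Marshall's sign rule, so it is the ground state and the eigenvalue is $E$. Inserting $\sigma^z_j\sigma^z_k$ in the loop traces gives (3.3).

Next let $z=e^{i\theta}$ and $v=\mathrm{diag}(z^{-1/2},z^{1/2})$. Then $z^{\mathsf m-n}|\alpha\rangle_g=|\alpha\rangle_{\tilde g}$ with $\tilde g=vgv^{-1}$. The pairing ${}_g\langle\alpha'|\alpha\rangle_{\tilde g}$ is the product, over the loops of $\alpha\cup\alpha'$, of the traces of their holonomies.

A simple loop on the cylinder punctured at $o$ is of one of three kinds. It is trivial, or it is parallel to one end, or it is a contractible loop surrounding $o$. In the first two cases the trace is 2. In the third it is

$$\mathrm{tr}(\tilde gg^{-1})=\mathrm{tr}\begin{pmatrix}z^{-1}&0\\2z-2&z\end{pmatrix}=2\cos\theta.$$

Sum against $\psi_\alpha\psi_{\alpha'}$. The sum is positive at $\theta=0$, so the two vectors are non-zero multiples of $|\Psi\rangle$ and $\langle\Psi'|$, and (3.2) follows. ∎

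## 4 Finite-size determinant representation

We evaluate (3.2) in a basis generated by the transfer matrices at the inhomogeneities. Their factorized form is the one that solves the quantum inverse problem [8, 13]. Bases of this kind, and twists of companion form, were introduced for separation of variables in [21].

Let $\mathcal P_L$ be the space of polynomials of degree less than $L$, and let $\varphi(x)=\prod_j(x-\xi_j)$. For $r$ holomorphic near the zeros of $\varphi$, let $\mathcal D_\varphi[r]$ be the determinant of the map

$$R(x)\mapsto R(x)-r(x)R(x+i)\mod\varphi$$

on $\mathcal P_L$. When the $\xi_j$ are distinct, evaluating at these points and expanding in Vandermonde determinants gives

$$\mathcal D_\varphi[r]=\sum_{I\subset\{1,\dots,L\}}\mu_I\prod_{j\in I}\big(-r(\xi_j)\big),\qquad\mu_I=\prod_{j\in I,\;k\notin I}\frac{\xi_j-\xi_k+i}{\xi_j-\xi_k}.\tag{4.1}$$

Write $|0\rangle$ for the state with all spins up.

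**Proposition 4.1.** *For the homogeneous chain,*

$$\langle\Psi'|z^{\mathsf m}|\Psi\rangle=\langle\Psi'|0\rangle\langle0|\Psi\rangle\;\mathcal D_{x^L}\Big[z\,\frac{\tau(x+\frac i2)^2}{(x+i)^{2L}}\Big].$$

*Proof —* Take the $\xi_j$ small and distinct. Put

$$U(x)=\frac{t_g(x+\frac i2)}{\varphi(x+i)},\qquad U_I=\prod_{j\in I}U(\xi_j),\qquad R_{jk}=\frac{\xi_j-\xi_k+iP_{jk}}{\xi_j-\xi_k+i}.$$

Since $\mathcal L_{aj}(\xi_j+\frac i2)=iP_{aj}$, we have $U(\xi_j)=R_{j,j-1}\cdots R_{j1}\,g_j\,R_{jL}\cdots R_{j,j+1}$. For $I=\{1,\dots,k\}$, the relation $R_{jl}R_{lj}=1$ then gives

$$U_I=g_1\cdots g_k\,(R_{1L}\cdots R_{1,k+1})\cdots(R_{kL}\cdots R_{k,k+1}).$$

The upper left entry of $g$ vanishes. Therefore $U_I|0\rangle$ and $\langle0|U_I$ have exactly $|I|$ down spins.

Moreover, $\langle0|U_I^2|0\rangle$ equals $(-1)^k$ times the diagonal element of the product of $R$-matrices in the state whose first $k$ spins are down. No exchange of spins contributes to this element. Indeed, site $k$ meets only up spins, so after one exchange it could not turn down again. The same then applies to sites $k-1,\dots,1$. Hence

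$$\langle0|U_I^2|0\rangle=(-1)^{|I|}/\mu_I.$$

These conclusions hold for every $I$. A permutation of the $\xi_j$ amounts to conjugation by operators $P_{j,j+1}R_{j,j+1}$, which preserve $|0\rangle$, $\langle0|$ and $\mathsf m$.

If $I\ne I'$, commutativity gives

$$\langle0|U_{I'}U_I|0\rangle=\langle0|U_{I\cap I'}\,U_{I\cup I'}|0\rangle=0,$$

because the numbers of down spins differ. We have thus found two biorthogonal bases, and

$$z^{\mathsf m}=\sum_I(-z)^{|I|}\mu_I\;U_I|0\rangle\langle0|U_I.$$

Let $\mathcal U(x)$ be the map $O\mapsto U(x)OU(x)$ on operators. These maps commute. By (4.1), the last identity reads $z^{\mathsf m}=\mathcal D_\varphi[z\,\mathcal U]\,(|0\rangle\langle0|)$, where the determinant has commuting entries. Reduction modulo $\varphi$ depends continuously on $\xi$, by Hermite's interpolation formula, so the identity persists at $\xi=0$. It remains to take its matrix element between $\langle\Psi'|$ and $|\Psi\rangle$. ∎

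Define the twisted kernel

$$K_\theta(x)=\frac1{2\pi}\Big(\frac{e^{i\theta}}{1-ix}+\frac{e^{-i\theta}}{1+ix}\Big)=\frac{\cos\theta-x\sin\theta}{\pi(1+x^2)}.$$

In particular $K_0=p_1=-K_\pi$.

**Theorem 4.1.** *For every even $L$,*

$$\chi_L(\theta)=\frac{\det_n\big[\delta_{jk}Z'(\lambda_j)+K_\theta(\lambda_j-\lambda_k)\big]}{\det_n\big[\delta_{jk}Z'(\lambda_j)+K_0(\lambda_j-\lambda_k)\big]}=\frac{\det(1+K_\theta)_{L^2(\nu)}}{\det(1+K_0)_{L^2(\nu)}}.\tag{4.2}$$

*Proof —* By (2.2), $\tau(x+\frac i2)/(x+i)^L\equiv Q(x-\frac i2)/Q(x+\frac i2)$ modulo $x^L$. Proposition 4.1, formula (3.2) and Appendix A then show that $\chi_L(\theta)$ is the numerator times a constant independent of $\theta$. The constant is fixed by $\chi_L(0)=1$. ∎

*Remark 4.1.* The numerator is the rational counterpart of the twisted Gaudin matrix in [13, Remark 4.1]. With $c=\cos\theta$, formula (4.2) gives $\chi_2=(3+c)/4$ and $\chi_4=(73+34c+c^2)/108$. Both agree with direct enumeration of link patterns.

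## 5 Local height probabilities in the thermodynamic limit

Let $\Delta_\ell(\theta)$ be the Fredholm determinant of $1+K_\theta$ on an interval of length $\ell$ with Lebesgue measure. The Bethe roots remain sparse near the ends of $J$, but this changes the determinant only by a bounded factor.

**Proposition 5.1.** *For fixed $\theta\in[0,\pi]$ and large $L$, we have $\det(1+K_\theta)_{L^2(\nu)}\asymp\Delta_\ell(\theta)$, where $\ell=|J|$.*

*Proof —* Let $\nu_t=t\nu+(1-t)\mathbf 1_J\,dx$ for $0\le t\le1$. Lebesgue measure on $J$ also satisfies (2.6), hence so does $\nu_t$. In particular $\nu_t$ has uniformly bounded mass on unit intervals.

The odd part of $K_\theta$ is a skew-adjoint operator on $L^2(\nu_t)$. The operator $K_0$ is positive, and Schur's test gives

$$0\le\langle f,K_0f\rangle\le\int|f|^2\,(p_1*\nu_t)\,d\nu_t\le\int|f|^2\,(1-c/d)\,d\nu_t.$$

Set $w=1$ if $\theta<\pi$, and $w=d$ if $\theta=\pi$. In both cases, for some $c_\theta>0$,

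$$\mathrm{Re}\,\langle f,(1+K_\theta)f\rangle\ge c_\theta\|w^{-1/2}f\|^2.$$

So $1+K_\theta$ is invertible, and

$$|\langle f_1,(1+K_\theta)^{-1}f_2\rangle|\le c_\theta^{-1}\|w^{1/2}f_1\|\,\|w^{1/2}f_2\|.\tag{5.1}$$

The variation formula for Fredholm determinants reads

$$\frac d{dt}\log\det(1+K_\theta)_{L^2(\nu_t)}=\int F_t\,d\nu-\int_JF_t\,dx,$$

where

$$F_t(x)=K_\theta(0)-\big\langle K_\theta(x-\cdot),\,(1+K_\theta)^{-1}K_\theta(\cdot-x)\big\rangle_{L^2(\nu_t)}.$$

Both $K_\theta$ and $K'_\theta$ are $O((1+|x|)^{-1})$, and they are $O((1+|x|)^{-2})$ when $\theta=\pi$. Since $d(u)\le d(x)+|x-u|$, the bound (5.1) gives $|F_t|+|F_t'|\le Cd$ on $J$. By (2.5), the derivative in $t$ is bounded uniformly in $t$ and $L$. ∎

The asymptotics of $\Delta_\ell$ are derived in Appendix B. Inserting $\ell=\frac2\pi\log L+O(1)$ in (B.1) and (B.2), and using (4.2), we obtain the following.

**Theorem 5.1.** *As $L\to\infty$ through even values,*

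$$\chi_L(\theta)\asymp L^{-\theta^2/2\pi^2}(\log L)^{-\theta^2/4\pi^2}\qquad\text{for each }\theta\in[0,\pi),$$

*whereas*

$$\chi_L(\pi)\asymp L^{-1/2}(\log L)^{1/4}.$$

*Remark 5.1.* The symbol of $1+K_\theta$ is $1+e^{-|k|+i\theta\,\mathrm{sgn}\,k}$. At $k=0$ it has a jump when $0<\theta<\pi$, and a zero when $\theta=\pi$. This is why the logarithmic exponent changes sign at $\theta=\pi$.

## 6 Correlation functions

Let $\Lambda_r=[-r,r]^2$. Let $\pi_1(r)$ be the $\mathbf P$-probability that the black cluster of $o$ reaches $\partial\Lambda_r$. Let $\pi_2(r)$ be the probability that the white cluster of $o^*$ does so as well. These are the one-arm and two-arm probabilities. Non-integer radii are rounded down.

Appendix C shows that, for $L\ge16$, for $16\le r\le L/2$, and for black vertices $x$ with $|x|\ge16$,

$$\chi_L(\tfrac\pi2)\asymp\pi_1(L/8),\qquad\mathbf P(o\leftrightarrow x)\asymp\pi_1(|x|/8)^2,\tag{6.1}$$

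$$\chi_L(\pi)\asymp\pi_2(L/8),\qquad\mathbf P_L(b_1,b_{1+r}\text{ on the same loop})\asymp\pi_2(r/8)^2.\tag{6.2}$$

**Theorem 6.1.** *For the critical random-cluster model with $q=4$ on the square lattice and $r\ge2$,*

$$\pi_1(r)\asymp r^{-1/8}(\log r)^{-1/16},\qquad\pi_2(r)\asymp r^{-1/2}(\log r)^{1/4}.$$

*The critical four-state Potts model on the square lattice satisfies (1.2) for $|x|\ge2$.*

*Proof —* Apply Theorem 5.1 with $L=8r$ in (6.1) and (6.2). By the Edwards–Sokal coupling [22], the left side of (1.2) is $\frac34\mathbf P(o\leftrightarrow x)$, and (6.1) applies again. Bounded values of $r$ and $|x|$ affect only the constants. ∎

**Theorem 6.2.** *There are $c,C>0$ such that, for every even $L$ and $1\le r\le L/2$, the ground state of the Heisenberg chain satisfies*

$$c\,\frac{\sqrt{\log(r+1)}}r\le(-1)^r\langle\sigma^z_1\sigma^z_{1+r}\rangle_L\le C\,\frac{\sqrt{\log(r+1)}}r.$$

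*The same bounds therefore hold for all $r\ge1$ in any limit $L\to\infty$ of these states.*

*Proof —* Combine (3.3), (6.2) and Theorem 6.1. For bounded $r$, the probability in (3.3) is bounded below because it suffices to fix finitely many tiles. ∎

*Remark 6.1.* Summing over $r$ shows that the staggered structure factor $\sum_{r=0}^{L-1}(-1)^r\langle\sigma^z_1\sigma^z_{1+r}\rangle_L$ is of order $(\log L)^{3/2}$.

## 7 Conclusion

The Fourier modes of the local height probability are twisted Gaudin determinants, and these can be estimated up to constants at the isotropic point. The modes $\theta=\pi/2$ and $\theta=\pi$ give the logarithmic corrections of the Potts model and of the Heisenberg chain.

We have not shown that the ratios in (1.1) and (1.2) converge. In particular, the amplitude predicted in [5] is not established here. It would require the limit of $\nu$ near the extreme roots, and a sharper comparison between the cylinder and the plane.

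## A A determinant identity

Write $F^\pm(x)=F(x\pm\frac i2)$ and $F^{\pm\pm}(x)=F(x\pm i)$. Let $\varphi=x^L$, $W=Q^2$ and $z=e^{i\theta}$. We show that

$$\mathcal D_\varphi[zW^-/W^+]\propto z^n\det\big[\delta_{jk}Z'(\lambda_j)+K_\theta(\lambda_j-\lambda_k)\big].\tag{A.1}$$

Throughout, we ignore non-zero factors independent of $z$. Related identities, leading to Slavnov's determinant, appear in [23].

After a shift of $R$ and multiplication by $W^+$, the left side is the determinant of $R\mapsto W^+R^--zW^-R^+$ modulo $\varphi$. By block triangularity, it is also the determinant of

$$\mathcal P_L\oplus\mathcal P_L\to\mathcal P_{2L},\qquad(R,V)\mapsto W^+R^--zW^-R^++\varphi V.$$

The zeros of $Q$ are real, so $W^+$ and $W^-$ are coprime. Hence $F\mapsto(F^+,F^-)\bmod W$ identifies $\mathcal P_{2L}$ with $(\mathbb C[x]/W)^2$. Our map becomes

$$(R,V)\mapsto\big(W^{++}R+\varphi^+V^+,\;-zW^{--}R+\varphi^-V^-\big)\mod W.$$

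The polynomials $Q^{\pm\pm}$ and $\varphi^\pm$ are invertible modulo $W$. Eliminate $R$ by a Schur complement, and multiply by $Q^{++}/(\varphi^+W^{--})$. This leaves the map

$$V\mapsto z\,\frac{V^+}{Q^{++}}+\mathfrak a\,\frac{V^-}{Q^{--}}\mod W,\qquad\mathfrak a=\frac{\varphi^-Q^{++}}{\varphi^+Q^{--}}=(-1)^ne^{2\pi iZ}.\tag{A.2}$$

By (2.1), $\mathfrak a(\lambda_j)=-1$ and $\mathfrak a'(\lambda_j)=-2\pi iZ'(\lambda_j)$.

Partial fractions parametrize $\mathcal P_L$ as $V=Q^+Q^-(f_1^++f_2^-)$, where $f_1$ and $f_2$ lie in the span of the functions $1/(x-\lambda_k)$. Change variables to $f_1$ and $f_3=zf_2-f_1$, which contributes the factor $z^n$. The right side of (A.2) is then $Q$ times

$$f_3+(1+\mathfrak a)f_1+zf_1^{++}+z^{-1}\mathfrak a\,(f_1+f_3)^{--}.$$

The residues and constant Laurent coefficients of this function at the $\lambda_j$ are coordinates on $\mathbb C[x]/W$. The residues are those of $f_3$, so the map is block triangular. For $f_3=0$ and $f_1=\sum_k a_k/(x-\lambda_k)$, the constant coefficient at $\lambda_j$ is

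$$\mathfrak a'(\lambda_j)a_j+zf_1(\lambda_j+i)-z^{-1}f_1(\lambda_j-i)=-2\pi i\Big(Z'(\lambda_j)a_j+\sum_kK_\theta(\lambda_j-\lambda_k)a_k\Big).$$

This proves (A.1).

## B Asymptotics of the Fredholm determinants

We prove that, as $\ell\to\infty$,

$$\log\frac{\Delta_\ell(\theta)}{\Delta_\ell(0)}=-\frac{\theta^2\ell}{4\pi}-\frac{\theta^2}{4\pi^2}\log\ell+O(1)\qquad(0\le\theta<\pi),\tag{B.1}$$

$$\log\frac{\Delta_\ell(\pi)}{\Delta_\ell(0)}=-\frac{\pi\ell}4+\frac14\log\ell+O(1).\tag{B.2}$$

Such Fisher–Hartwig asymptotics are classical for many symbols; see for instance [24]. We give direct proofs for ours.

**The case of a jump.** All estimates are uniform for $\theta$ in a compact subset of $[0,\pi)$. We identify a symbol $a(k)$ with convolution by $\check a(x)=\frac1{2\pi}\int a(k)e^{ikx}dk$. Let $\Pi$ be the restriction to $[0,\ell]$, and set

$$\sigma=1+e^{-|k|+i\theta\,\mathrm{sgn}\,k},\qquad f=\partial_\theta\log\sigma,\qquad A=\Pi\sigma\Pi.$$

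Since $\mathrm{Re}\,\sigma\ge c>0$, the inverse of $A$ on $L^2[0,\ell]$ is bounded uniformly in $\ell$. From $\partial_\theta A=A\,\Pi f\Pi+\Pi\sigma(1-\Pi)f\Pi$ we get

$$\partial_\theta\log\Delta_\ell=\frac\ell{2\pi}\int f\,dk+\int_{\mathbb R\setminus[0,\ell]}B(x)\,dx,$$

$$B(x)=\int_0^\ell\check f(x-y)\,\big[A^{-1}K_\theta(\cdot-x)\big](y)\,dy.$$

Since $\int\log\sigma\,dk=\frac{\pi^2}6-\frac{\theta^2}2$, the first term is $-\theta\ell/2\pi$.

The one-sided limits of $\sigma$ at $0$ are $\sigma_\pm=2\cos(\theta/2)e^{\pm i\theta/2}$, so $f$ jumps by $i$ there. Both $\check f$ and $K_\theta$ are bounded, and integration by parts gives

$$\check f(x)=-\frac1{2\pi x}+O(x^{-2}),\qquad K_\theta(x)=-\frac{\sin\theta}{\pi x}+O(x^{-2}).\tag{B.3}$$

Let $u=\mathrm{dist}(x,[0,\ell])$. By Cauchy–Schwarz, $|B(x)|\le C\min(1,\ell/u^2)$. So the regions $u\le1$ and $u\ge\ell$ contribute $O(1)$.

For $1\le u\le\ell$ we compare $\sigma$ with the symbol $\sigma^0$ equal to $\sigma_\pm$ on $\pm k>0$. Put $\beta=\theta/2\pi$ and, for $\zeta\notin[0,\ell]$,

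$$X(\zeta)=\Big(\frac\zeta{\zeta-\ell}\Big)^\beta,\qquad Y(\zeta)=\frac i{2\pi}\,\frac{1-X(\zeta)/X(x)}{\zeta-x}.$$

Then $Y(\zeta)=\frac1{2\pi i}\int_0^\ell\frac{w(y)}{y-\zeta}\,dy$, where the jump of $Y$ is

$$w(y)=Y_+(y)-Y_-(y)=-\frac{\sin\pi\beta}{\pi X(x)(y-x)}\Big(\frac y{\ell-y}\Big)^\beta.$$

Extend $w$ by zero. Since $\sigma_+X_+=\sigma_-X_-$ on $(0,\ell)$, we have there

$$\sigma^0w=\sigma_+Y_+-\sigma_-Y_-=-\frac{\sin\theta}{\pi(y-x)}.\tag{B.4}$$

Fix $0<\varepsilon<\frac12-\beta$, so that $|\sigma-\sigma^0|\le C|k|^\varepsilon$. Let $\delta(y)$ be the distance from $y$ to the complement of $(0,\ell)$. Then $|w'|\le C|w|/\delta$, and

$$\|(\sigma-\sigma^0)w\|_2^2\le C\iint\frac{|w(y)-w(y')|^2}{|y-y'|^{1+2\varepsilon}}\,dy\,dy'\le C\int_0^\ell\frac{w^2}{\delta^{2\varepsilon}}\,dy\le Cu^{-1-2\varepsilon}.$$

For the middle inequality, use the derivative bound when $|y-y'|<\frac12\max(\delta(y),\delta(y'))$, and the triangle inequality otherwise. For the last, note that when $x=-u$,

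$$|w(y)|\le\frac C{y+u}\Big(\frac yu\Big)^\beta\Big(\frac\ell{\ell-y}\Big)^\beta.$$

When $x=\ell+u$, replace $y$ by $\ell-y$ and $\beta$ by $-\beta$ on the right side. These bounds also give $\|w\|_2\le Cu^{-1/2}$.

By (B.3) and (B.4), $A^{-1}K_\theta(\cdot-x)=w+O(u^{-1/2-\varepsilon})$ in $L^2$. Using (B.3) once more,

$$B(x)=iY(x)+O(u^{-1-\varepsilon})=-\frac\beta{2\pi}\,\frac\ell{u(u+\ell)}+O(u^{-1-\varepsilon}).$$

The two sides of the interval together give $\int B=-\frac\theta{2\pi^2}\log\ell+O(1)$. Integration in $\theta$ yields (B.1).

**The case of a zero.** Here we follow Kac [25]. Let $S_0,\dots,S_m$ be a random walk with step density $p_1$, conditioned on $S_m=S_0=0$, and let $\mathsf R_m=\max_jS_j-\min_jS_j$. Since $p_1^{*m}=p_m$ and $p_m(0)=1/\pi m$,

$$\mathrm{tr}\,(\Pi K_0\Pi)^m=\frac{\mathbb E(\ell-\mathsf R_m)_+}{\pi m}.$$

Expanding both logarithms gives

$$\log\frac{\Delta_\ell(\pi)}{\Delta_\ell(0)}=-\frac{\pi\ell}4+\frac2\pi\sum_{m\text{ odd}}\frac{\mathbb E\min(\mathsf R_m,\ell)}{m^2}.\tag{B.5}$$

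The terms $m>\ell$ contribute $O(1)$.

Up to the first time $j$ with $|S_j|>t$, the bridge has density $p_{m-j}(S_j)/p_m(0)\le m^2/t^2$ with respect to the free walk. Hence $\mathbb P(\mathsf R_m>t)\le4m^2/t^2$, and $\mathbb E(\mathsf R_m-\ell)_+\le4m^2/\ell$. In the terms $m\le\ell$ we may therefore replace the minimum by $\mathsf R_m$, at a total cost $O(1)$.

Kac's identity $\mathbb E\max_jS_j=\sum_{j=1}^m\mathbb E(S_j)_+/j$ holds for exchangeable increments [25]. Here

$$\mathbb E(S_j)_+=\pi m\int_0^\infty x\,p_j(x)\,p_{m-j}(x)\,dx=\frac{j(m-j)}{\pi m}\,\eta\Big(\frac jm\Big),\qquad\eta(t)=\frac{\log\frac{1-t}t}{1-2t}.$$

The function $\eta$ is symmetric about $\frac12$ and monotone on each side, with $\int_0^1\eta=\pi^2/4$. Therefore

$$\mathbb E\,\mathsf R_m=\frac1\pi\sum_{j=1}^{m-1}\eta(j/m)=\frac{\pi m}4+O(\log(m+1)).$$

Substituting in (B.5) proves (B.2).

## C From the cylinder to arm probabilities

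We prove (6.1) and (6.2). We use the spatial Markov property, comparison of boundary conditions, finite energy and the FKG inequality [22]. We also use two facts valid at $q=4$ for both colours [9, 26].

- **Crossing.** A rectangle of bounded aspect ratio is crossed lengthwise with probability bounded below, whatever the configuration at distance greater than its width.
- **Mixing.** The probability of an event in $\Lambda_r$ changes by at most a constant factor when the boundary condition on $\Lambda_{2r}$ is changed.

Both apply to planar regions of the cylinder, uniformly in its length.

Each event in (6.1) and (6.2) implies the corresponding arm event around its one or two marked points; see (3.1). Mixing then gives the upper bounds.

For the lower bounds in (6.1), use crossings and FKG to add a black circuit around each marked point, met by its arm. Join the circuit to a non-contractible black cycle, or to the other circuit. In the first case $N=0$.

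The lower bounds in (6.2) need a version of Kesten's separation argument [27], which we give in full.

**Exploration.** Fix $\varrho\ge2$. Follow the loop through $b_1$ in both directions, revealing the tiles it visits, until it closes or both ends reach $\partial\Lambda_\varrho$. The second outcome has $\mathbf P$-probability $\pi_2(\varrho)$. It produces a curve $\Gamma$ that splits $\Lambda_\varrho$ into a black side and a white side, and $\partial\Lambda_\varrho$ into a black arc and a white arc. Every black vertex of a revealed tile that lies on the black side is connected to $o$. The analogous statement holds for white vertices and $o^*$.

Let $\Omega$ be a set of tiles such that those outside $\Lambda_\varrho$ do not touch the white arc. Let $\Omega'$ consist of its unrevealed tiles that are not on the white side. All black vertices shared by $\Omega'$ and $\Omega\setminus\Omega'$ are connected to $o$. Comparison of boundary conditions gives:

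$(*)$ *Given $\Gamma$ and any configuration outside $\Omega'$, the black diagonals in $\Omega'$ stochastically dominate those of the free measure on $\Omega$.*

The same holds with the colours exchanged. For small $\delta>0$, call $\Gamma$ good if both arcs have length at least $\delta\varrho$. Let $\kappa(\varrho)$ be the $\mathbf P$-probability of obtaining a good curve. Every curve is good when $\delta\varrho\le1$.

**Bad curves rarely continue.** Suppose, say, that the white arc is shorter than $\delta\varrho$. Surround it with at least $c\log(1/\delta)$ disjoint dyadic annuli of radius at most $\varrho/2$. A white path from $o^*$ to $\partial\Lambda_{2\varrho}$ must, after it last leaves the white arc, cross each annulus $\Omega$ within $\Omega'$. By $(*)$ and the crossing estimate, each annulus blocks such paths with conditional probability at least $c$. Hence

$$\pi_2(2\varrho)\le\kappa(\varrho)+\epsilon\,\pi_2(\varrho),\qquad\text{where }\epsilon=\epsilon(\delta)\to0\text{ as }\delta\to0.$$

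Let $R=L/8$ or $R=r/8$. We may assume $R$ large, by finite energy. Iterate the inequality along $\varrho_k=\lfloor2^{-k}R\rfloor$ until $\delta\varrho_k\le1$. This gives $\pi_2(R)\le2\sum_{k\ge1}\epsilon^{k-1}\kappa(\varrho_k)$. So for some $k\ge1$,

$$\kappa(\varrho_k)\ge\tfrac14(2\epsilon)^{1-k}\,\pi_2(R).\tag{C.1}$$

**Good curves can be extended.** Take $R=L/8$ and $\varrho=\varrho_k$. By mixing, $\Gamma$ is good with $\mathbf P_L$-probability at least $c\kappa(\varrho)$.

Given a good $\Gamma$, choose two disjoint corridors outside $\Lambda_\varrho$, attached to the middle thirds of the two arcs. The black corridor leads to a ring around the cylinder above the box, and the white corridor to a ring below it. Inside $\Lambda_{2\varrho}$ their widths are at least of order $\delta\varrho$. Further out they run vertically, with width proportional to the distance from $o$. They consist of at most $C(\delta)+Ck$ rectangles of bounded aspect ratio. When $\delta\varrho$ is bounded, the first portions are replaced by fixed paths, using finite energy.

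Let $\Omega$ be the union of $\Lambda_\varrho$ and the black corridor. Under the free measure on $\Omega$, consider the event that a black circuit around $b_1$ in $\Lambda_{\varrho/2}$ is connected to a non-contractible black cycle in the ring. By crossings and FKG, it has probability at least $c(\delta)a^k$, where $a>0$ does not depend on $\delta$.

The curve $\Gamma$ meets every circuit around $b_1$. By $(*)$, the vertex $o$ is therefore connected to a non-contractible cycle with conditional probability at least $c(\delta)a^k$. Given this, the same argument applies to $o^*$, since it involves different tiles. When both events occur, the loop through $b_1$ is non-contractible. Thus

$$\chi_L(\pi)\ge c(\delta)\,a^{2k}\,\kappa(\varrho_k).$$

Choose $\delta$ so that $2\epsilon\le a^2$. Then (C.1) gives $\chi_L(\pi)\ge c\,\pi_2(L/8)$.

For two marked points, take $R=r/8$ and explore around both $b_1$ and $b_{1+r}$. By mixing and self-duality, both curves are good with probability at least $c\kappa(\varrho_k)^2$. Join the black arcs by a corridor passing above the boxes, and the white arcs by one passing below.

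The same argument, with $a$ decreased if necessary, connects the two black sides and the two white sides with probability at least $c(\delta)a^{2k}$. A black cluster and a white cluster share at most one loop, so $b_1$ and $b_{1+r}$ then lie on the same loop. By (C.1), this has probability at least $c\,\pi_2(r/8)^2$, which completes the proof of (6.2).
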